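\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\GK}{GKdim}
\newcommand{\LL}{\mathcal{L}}
\numberwithin{equation}{section}

\begin{document}

\title[Dimensions of finitely presented graded algebras]{On the Gelfand--Kirillov dimensions of finitely presented graded algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We encode the runs of counter machines in quadratic algebras and determine the set of Gelfand--Kirillov dimensions of finitely presented connected graded algebras. It consists of $0$, $1$, $\infty$ and the real numbers $\alpha\ge 2$ which are upper limits of computable sequences of rationals. All these values are attained by quadratic algebras over any field containing $\mathbb{F}_p(\tau)$. In particular there is no gap between $2$ and $3$. The values $\alpha\ge2$ are also attained by finitely presented graded Lie algebras.
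\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

In~\cite{BK} Borho and Kraft showed that every real number $\alpha\ge2$ is the Gelfand--Kirillov dimension of a finitely generated algebra. By Bergman's gap theorem the only other finite values are $0$ and $1$ (see~\cite[Chapter 2]{KL}). We consider the corresponding problem for finitely presented connected graded algebras (see~\cite{U} for background on their growth). A finitely presented monomial algebra has integer or infinite dimension~\cite{U}, whereas Belov and Ivanov constructed finitely presented semigroups of non-integer dimension~\cite{BI}.

The interval $(2,3)$ is of special interest in the graded case. Artin and Stafford~\cite{AS} conjectured, and Smoktunowicz~\cite{S} proved, that it does not contain the dimension of any finitely generated connected graded domain. As far as we know, it has remained open whether finitely presented connected graded algebras have the same gap. We show that they do not, and we find all the dimensions that occur.

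\begin{definition}
A real number $\alpha$ is \emph{limsup-computable} if $\alpha=\limsup_s\alpha_s$ for some computable sequence $(\alpha_s)$ of rational numbers.
\end{definition}

These are the $\Pi_2$ numbers of~\cite{ZW}. They include all computable numbers, such as $5/2$ and $e$. Our main result is Theorem~\ref{main}: the dimensions of finitely presented connected graded algebras form the set
$$
\mathcal{D}=\{0,1,\infty\}\cup\{\alpha\ge2:\ \alpha\text{ is limsup-computable}\}.
$$
No other value occurs over any field. Every value occurs over each field of characteristic $p>0$ which is not algebraic over $\mathbb{F}_p$. For a fixed field of characteristic zero our results are only partial: we obtain all rational values $\alpha>3$, but we do not decide whether the interval $(2,3)$ is empty there.

The construction has two steps. In Section~\ref{sec test} we use quadratic relations to carry a vector along a word, multiplying it by a matrix at each letter. The word survives only if a certain matrix coefficient vanishes. Relations of this kind go back to Anick~\cite{A}. Piontkovski~\cite{P} combined them with the failure of the Skolem--Mahler--Lech theorem in characteristic $p$ to obtain algebras of linear growth with irrational Hilbert series, and this is the earlier work closest to ours. We need a version in which finitely many overlapping conditions are imposed along the whole word, while the growth changes only by a constant factor. This already yields, in Section~\ref{sec A}, an algebra of dimension $5/2$.

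In Sections~\ref{sec B} and~\ref{sec machines} we write the value $k$ of a counter as $y^{p^k}$. A word of length $N$ then records a computation whose counters do not exceed $\log_pN$. Deterministic steps contribute only powers of $\log N$ to the growth, so the machine can afford to check its whole configuration before each nondeterministic choice. The number of choices determines the dimension. The use of counter machines in presentations is classical (see~\cite{KS}), and a model for describing a growth invariant by a computability condition is~\cite{HM}. In Section~\ref{sec Lie} we transfer the results to Lie algebras.

The table lists the quadratic algebras that we construct. In it $\tau$ is an indeterminate.

\begin{table}[htb]
\begin{tabular}{|c|c|c|c|}
\hline
Algebra & $K$ contains & Dimension & Reference\\ \hline
$A(q,d)$, $d>q\ge2$ & $\mathbb{Q}$ or $\mathbb{F}_p(\tau)$ & $2+\log_qd$ & Proposition~\ref{family A}\\ \hline
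$A'(q,d)$, $q=p^v$, $d\ge2$ & $\mathbb{F}_p(\tau)$ & $2+\log_qd$ & Proposition~\ref{family A}\\ \hline
$B(M)$, $M$ a machine & $\mathbb{F}_p(\tau)$ & any limsup-computable $\alpha\ge2$ & Theorem~\ref{main}\\ \hline
\end{tabular}
\end{table}

\section{Preliminaries}

Let $K$ be a field. A graded $K$-algebra $A=\bigoplus_{n\ge0}A_n$ is connected if $A_0=K$. If it is also finitely generated, then
\begin{equation}\label{GK}
\GK A=\limsup_{N\to\infty}\frac{\log\gamma_A(N)}{\log N},\qquad\text{where}\quad\gamma_A(N)=\sum_{n\le N}\dim A_n.
\end{equation}
The same formula holds for finitely generated positively graded Lie algebras. An algebra is \emph{quadratic} if it is defined by finitely many generators of degree one and by homogeneous relations of degree two. We write $f\asymp g$ if $f/g$ and $g/f$ are bounded.

\begin{proposition}\label{necessary}
If $A$ is a finitely presented connected graded algebra over any field, then $\GK A\in\mathcal{D}$.
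\end{proposition}

\begin{proof}
Fix a finite homogeneous presentation. Its coefficients generate a subfield $K_0$, which is a finite extension of a rational function field over the prime field. Hence linear algebra over $K_0$ is effective, and $\gamma_A$ is a computable function. By~\eqref{GK}, $\GK A$ is infinite or limsup-computable. If $\GK A<2$, then $\GK A\in\{0,1\}$ by Bergman's gap theorem~\cite[Chapter 2]{KL}.
\end{proof}

Let $\Sigma$ be a finite alphabet and let $\Sigma^*$ be the free monoid on it. Given finite dimensional spaces $A_a$ and subspaces $R_{ab}\subseteq A_a\otimes A_b$, for $a,b\in\Sigma$, let $A$ be the quadratic algebra generated by $\bigoplus_aA_a$ with relations $\bigoplus_{a,b}R_{ab}$. We call $A$ a \emph{$\Sigma$-quadratic algebra}. We have $A=\bigoplus_{w\in\Sigma^*}A_w$, where for $w=a_1\cdots a_n$
\begin{equation}\label{component}
A_w=(A_{a_1}\otimes\dots\otimes A_{a_n})\Big/\sum_{i=1}^{n-1}A_{a_1}\otimes\dots\otimes R_{a_ia_{i+1}}\otimes\dots\otimes A_{a_n}.
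\end{equation}

\begin{definition}
A $\Sigma$-quadratic algebra $A$ \emph{realizes} a language $\LL\subseteq\Sigma^*$ if
$$
\LL=\{w:A_w\ne0\}\qquad\text{and}\qquad\sup_w\dim A_w<\infty.
$$
\end{definition}

In this case $\gamma_A\asymp\gamma_\LL$, where $\gamma_\LL(N)$ is the number of words of length at most $N$ in $\LL$.

\begin{example}\label{monomial}
A language defined by forbidding some factors of length two is realized by the corresponding monomial algebra.
\end{example}

The next lemma is a variant of the Segre product of quadratic algebras (see~\cite[Chapter 3]{PP}).

\begin{lemma}\label{intersection}
The intersection of two realizable languages in $\Sigma^*$ is realizable.
\end{lemma}

\begin{proof}
Let $A$ and $B$ realize them, with relation spaces $R_{ab}$ and $S_{ab}$. Define a $\Sigma$-quadratic algebra $C$ by $C_a=A_a\otimes B_a$ and the relation spaces
$$
R_{ab}\otimes(B_a\otimes B_b)+(A_a\otimes A_b)\otimes S_{ab},
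$$
with the tensor factors suitably reordered. Since $(U\otimes V)/(U'\otimes V+U\otimes V')=(U/U')\otimes(V/V')$, formula~\eqref{component} gives $C_w\cong A_w\otimes B_w$ for all $w$.
\end{proof}

\section{Construction of the algebra associated with a matrix test}\label{sec test}

\begin{definition}
A \emph{matrix test} is a pair $(\Gamma,\varphi)$, where $\Gamma\subseteq\Sigma$ and $\varphi\colon\Sigma^*\to K$ has the form
$$
\varphi(w)=\lambda\,\mu(w)\,\kappa
$$
for a monoid homomorphism $\mu\colon\Sigma^*\to M_h(K)$, a row $\lambda$ and a column $\kappa$. A \emph{$\Gamma$-block} is a word $mum'$ with $m,m'\in\Gamma$ and $u\in(\Sigma\setminus\Gamma)^*$. A word \emph{passes} the test if every $\Gamma$-block $mum'$ which is a factor of it has $u$ nonempty and $\varphi(mum')=0$.
\end{definition}

Using diagonal matrices, we can take for $\varphi$ any linear combination of monoid homomorphisms $\Sigma^*\to K^\times$.

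\begin{proposition}\label{test}
The language of the words that pass a given matrix test is realizable.
\end{proposition}

\begin{proof}
We may assume that $\mu(m)\kappa\ne0$ for all $m\in\Gamma$. Indeed, replacing $\lambda$, $\mu$, $\kappa$ by $\lambda\oplus0$, $\mu\oplus1$, $\kappa\oplus1$ achieves this without changing $\varphi$. Let $V=K^h$ be the space of rows. For $m\in\Gamma$ and $a\notin\Gamma$ set
$$
A_m=Km\qquad\text{and}\qquad A_a=Ka^-\oplus\{a^v:v\in V\}\oplus Ka^+,
$$
where the middle summand is a copy of $V$. We say that $m$, $a^-$, $a^v$, $a^+$ have types $\Gamma$, $-$, $V$, $+$, respectively. We declare a product of two such elements to be zero unless their pair of types is one of
\begin{equation}\label{types}
(-,-),\ (-,V),\ (V,+),\ (+,+),\ (\Gamma,-),\ (\Gamma,V),\ (V,\Gamma),\ (+,\Gamma).
\end{equation}
For $a,b\notin\Gamma$, $m\in\Gamma$ and $v\in V$ we also impose
\begin{align}
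a^vb^+&=a^-b^{v\mu(b)},\label{transport}\\
m\,a^{\lambda\mu(ma)}&=0,\label{left}\\
a^vm&=0\qquad\text{if }v\mu(m)\kappa=0.\label{right}
\end{align}

Write $w=u_0m_1u_1\cdots m_su_s$ with $m_i\in\Gamma$ and $u_i\in(\Sigma\setminus\Gamma)^*$. If $u_i$ is empty for some $0<i<s$, then $A_w=0$ by~\eqref{types}, as required. Assume that this is not the case. The spaces $A_{m_i}$ are one dimensional and each relation in~\eqref{component} involves letters from only one $u_i$. Therefore
$$
A_w\cong N_0\otimes\dots\otimes N_s,
$$
where $N_i$ is the tensor product of the spaces attached to the letters of $u_i$, modulo the relations involving these letters. If $u_i$ is empty, then $N_i=K$.

Let $u_i=a_1\cdots a_n$ with $n\ge1$, and consider first the relations inside $u_i$. By~\eqref{types} the only products that remain are
$$
e^-=a_1^-\cdots a_n^-,\qquad e^+=a_1^+\cdots a_n^+,\qquad e_k(v)=a_1^-\cdots a_{k-1}^-\,a_k^v\,a_{k+1}^+\cdots a_n^+.
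$$
The two sides of~\eqref{transport} admit the same types of neighbours, both on the left and on the right. So the only effect of~\eqref{transport} is to give $e_k(v)=e_{k+1}(v\mu(a_{k+1}))$ for $k<n$, and the quotient is
$$
Ke^-\oplus e_n(V)\oplus Ke^+,\qquad\text{with }e_n(V)\cong V.
$$
If $i>0$, the relations with $m_i$ kill exactly the span of $e^+$ and of
$$
e_1(\lambda\mu(m_ia_1))=e_n(\lambda\mu(m_iu_i)).
$$
If $i<s$, the relations with $m_{i+1}$ kill exactly the span of $e^-$ and of $e_n(W)$, where $W$ is the hyperplane $\{v:v\mu(m_{i+1})\kappa=0\}$.

Thus $e^+\ne0$ in $N_0$ and $e^-\ne0$ in $N_s$, and both spaces have dimension at most $h+2$. For $0<i<s$ we obtain
$$
N_i\cong V/\bigl(K\lambda\mu(m_iu_i)+W\bigr),
$$
which is one dimensional if $\varphi(m_iu_im_{i+1})=0$ and is zero otherwise. Hence $A_w\ne0$ if and only if $w$ passes the test, and $\dim A_w\le(h+2)^2$.
\end{proof}

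The characteristic enters only through the following observation, which goes back to Lech~\cite{L}.

\begin{lemma}\label{Lech}
Let $K$ have characteristic $p$, let $\tau\in K$ be transcendental over $\mathbb{F}_p$, and let $n\ge1$. Then $(1+\tau)^n-\tau^n-1=0$ if and only if $n=p^k$ for some $k\ge0$.
\end{lemma}

\begin{proof}
Write $n=p^km$ with $p\nmid m$, so that $(1+\tau)^n=(1+\tau^{p^k})^m$. If $m=1$ the expression vanishes. If $m>1$, its coefficient at $\tau^{p^k}$ is $m\ne0$.
\end{proof}

\section{The families $A(q,d)$ and $A'(q,d)$}\label{sec A}

\begin{notation}
In this section and the next one, the alphabet consists of letters $x$ and $y$ with various subscripts. A \emph{closed interval} of a word is a maximal string of $y$'s that lies between two $x$'s.
\end{notation}

Fix integers $q,d\ge2$ and take the letters $x_{c,\varepsilon}$ and $y_\varepsilon$, where $1\le c\le d$ and $\varepsilon\in\mathbb{Z}/2$. Let $\LL(q,d)$ be the set of words such that
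\begin{enumerate}
\item every factor of length two has the form $x_{c,\varepsilon}y_\varepsilon$, $y_\varepsilon y_\varepsilon$ or $y_\varepsilon x_{c,\varepsilon+1}$;
\item the lengths $n,n'$ of any two consecutive closed intervals satisfy $n'=qn$.
\end{enumerate}
If $q$ is a power of a prime $p$, let $\LL'(q,d)$ be the subset of words such that moreover
\begin{enumerate}
\item[(3)] the length of every closed interval is a power of $p$.
\end{enumerate}

\begin{proposition}\label{family A}
\begin{enumerate}
\item[(a)] If $K^\times$ has an element $\tau$ of infinite order and $d>q$, then $\LL(q,d)$ is realized by a quadratic algebra $A(q,d)$.
\item[(b)] If $K\supseteq\mathbb{F}_p(\tau)$ and $q$ is a power of $p$, then $\LL'(q,d)$ is realized by a quadratic algebra $A'(q,d)$.
\end{enumerate}
In both cases the growth function satisfies $\gamma(N)\asymp N^{2+\log_qd}$.
\end{proposition}

\begin{proof}
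Condition~(1) is covered by Example~\ref{monomial}. Let $|w|_a$ denote the number of occurrences of $a$ in $w$. Given~(1), condition~(2) is equivalent to passing the two tests
$$
\Gamma_\varepsilon=\{x_{c,\varepsilon}:1\le c\le d\},\qquad\varphi_\varepsilon(w)=\tau^{q|w|_{y_\varepsilon}}-\tau^{|w|_{y_{\varepsilon+1}}}.
$$
By Lemma~\ref{Lech}, condition~(3) is equivalent to passing the test in which $\Gamma$ is the set of all the $x$'s and
\begin{equation}\label{power test}
\varphi(w)=(1+\tau)^{n}-\tau^{n}-1,\qquad n=\text{the number of $y$'s in $w$}.
\end{equation}
Both languages are therefore realizable, by Proposition~\ref{test} and Lemma~\ref{intersection}.

There are $O(N^2)$ words of length at most $N$ with at most one $x$. Omitting subscripts, the other words are
$$
y^a\,x\,y^{n}\,x\,y^{qn}\,x\c
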